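# Monomial space can be superpolynomially smaller than clause space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the memory needed to refute a formula in Resolution and in Polynomial Calculus with Resolution (PCR). For every constant $c$ we construct 3-CNFs with at most $N$ clauses that have PCR refutations of *constant* monomial space but require clause space $(\log N)^c$ in Resolution. With other parameters, the monomial space is $O((\log N)^{3/4})$ and the clause space is $2^{\Omega((\log N)^{1/4})}$. Both results hold over every field. Thus clause space is bounded by no function of monomial space, and by no polynomial in monomial space and $\log N$.

The main tool is a lifting theorem. It turns a lower bound on decision tree depth into a lower bound on clause space, for refutations of any length, while keeping the monomial space small.

## 1 Introduction

The space of a refutation is the memory needed to verify it when lines may be erased and axioms may be read again. Its study began with [ET01, ABRW02]; see [Nor13] for a survey. The standard measure for Resolution is *clause space* (CSpace), the number of clauses held at one time. For Polynomial Calculus [CEI96] and its extension PCR [ABRW02] it is *monomial space* (MSpace), the number of monomials held at one time.

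PCR writes a clause as one monomial, so $\mathrm{MSpace}(\varphi)\le \mathrm{CSpace}(\varphi)+O(1)$. In terms of size, PCR is exponentially stronger than Resolution. In terms of space, the only published separation we know is by a constant factor: the CNF consisting of all $2^n$ clauses of width $n$ on $n$ variables needs clause space about $n$, and has monomial space $2n/3+O(1)$ [ABRW02].

Later work mostly showed that the two measures behave alike. Space lower bounds were extended from Resolution to PCR for versions of the pigeonhole principle, some Tseitin formulas and random 3-CNFs [FLN+15, FLM+25, BBG+17]. A 3-CNF that needs Resolution width $w$ needs clause space $w-O(1)$ [AD08] and monomial space $\Omega(\sqrt w)$ [GKT25]. Papamakarios and Razborov [PR22] proved that the two measures are equivalent up to polynomial and $\log n$ factors, where $n$ is the number of variables, once each is multiplied by the logarithm of the proof length.

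This leaves open whether the measures themselves are polynomially related. We show that they are not.

**Results.** The following hold over every field and for all sufficiently large $N$ (Theorem 7.1).

1. For each fixed integer $c\ge1$, some 3-CNF with at most $N$ clauses has monomial space $O(c^3)$ and clause space at least $(\log N)^c$.
2. Some 3-CNF with at most $N$ clauses has monomial space $O((\log N)^{3/4})$ and clause space $2^{\Omega((\log N)^{1/4})}$.

Both come from one construction. Take a sequence of shallow decision trees in which the first always accepts and the last always rejects. Every input has a *drop*, a point where one tree accepts and the next rejects. Our formula asserts that some input has no drop. It encodes the input by giving each leaf a *level*, so that in every tree the leaf reached has strictly the highest level.

A few binomials can say that the highest leaf of a tree accepts, so PCR can move along the sequence in small space. A few clauses can in effect record only lower bounds on levels. These remain true if we change the input and raise some levels. We use this to turn a small-space Resolution refutation into an algorithm that finds a drop with few queries.

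**Outline of the paper.** Section 2 gives the definitions.

Section 3 constructs shallow trees for which drops are hard to find. It uses the standard iteration problem from local search [JPY88]. The construction is close in spirit to the theorem of [PR22] that narrow Resolution refutations can be carried out in small space in depth-2 Frege.

Section 4 defines the formulas and states the lifting theorem. Section 5 proves the upper bound, using the evaluation order familiar from tree-like Resolution space [ET01]. A routine derivation is deferred to Appendix A.

Section 6 proves the lower bound, and uses three earlier ideas. Reading the configurations of a substituted formula in terms of the original variables follows [BN11]. Satisfying clauses through small disjoint pieces is the method of [ABRW02, BG03, BBG+17]. Shrinking an interval of the refutation whose ends are forced true and false is the method of [GKT25].

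Section 7 deduces the separations. The proofs use no external theorem.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and identify true with $1$. A 3-CNF has at most three literals in each clause. A partial assignment *satisfies* a clause if it makes one of its literals true, and *falsifies* it if it makes all of them false.

A **refutation** of a CNF $\varphi$ is a sequence $M_0=\emptyset,M_1,\dots,M_\tau$ of sets of lines, called **configurations**. Each step downloads an axiom, adds a line inferred from lines in memory, or erases lines.

In **Resolution**, lines are clauses and the axioms are the clauses of $\varphi$. From $C\vee z$ and $C'\vee\neg z$ one infers $C\vee C'$. The last configuration contains the empty clause. $\mathrm{CSpace}(\varphi)$ is the minimum of $\max_t|M_t|$ over all refutations.

In **PCR** over a field $\mathbb F$, each variable $z$ has a formal twin $\bar z$, and lines are polynomials. The axioms are $z^2-z$ and $z+\bar z-1$ for each $z$, and the monomials
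$$\mathrm{tr}(C)=\prod_{z\in C}\bar z\prod_{\neg z\in C}z\qquad(C\in\varphi).$$
One may take a linear combination of two lines, or multiply a line by a variable or a twin. The last configuration contains $1$. $\mathrm{MSpace}_{\mathbb F}(\varphi)$ is the minimum over all refutations of the largest number of monomials in a configuration. We count monomials with repetitions, which only strengthens our upper bounds.

### 2.1 Decision trees and chains

Fix a finite nonempty set $\Omega$ of inputs, a finite set $\Sigma$ of answers, a finite set $Q$ of queries $q:\Omega\to\Sigma$, and a depth $k\ge1$.

A **node** is a sequence $\sigma=(q_1,a_1,\dots,q_h,a_h)$ of queries and answers, with $0\le h\le k$. It is the *root* if $h=0$ and a *leaf* if $h=k$. A **slot** is a sequence $u=\sigma q$, where $\sigma$ is a node other than a leaf and $q\in Q$. Its children are the nodes $ua$ for $a\in\Sigma$.

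A **place** is a slot or a node other than the root. A slot $u$ is **above** a place $p$ if $u$ is a prefix of $p$, where we allow $u=p$. At most $k$ slots are above any place. An input $x$ **reaches** a node or slot if $q_j(x)=a_j$ for every answer $a_j$ in it.

A **tree** is a complete decision tree of depth $k$ over $Q$, with each leaf labelled accepting or rejecting. We regard it as a set of nodes and slots, so different trees may share places. Every input reaches exactly one leaf of a tree. The slots of the tree that it reaches are exactly the $k$ slots above that leaf.

**Definition 2.1 (chain).** A **chain** is a sequence $\mathcal T=(T_0,\dots,T_L)$ of trees such that all leaves of $T_0$ accept and all leaves of $T_L$ reject. A **drop** of $x$ is an index $t$ such that $T_t$ accepts $x$ and $T_{t+1}$ rejects $x$. We write $D(\mathcal T)$ for the least worst-case number of queries from $Q$ with which a deterministic algorithm can find a drop.

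There is no restriction on the length $L$.

## 3 A hard chain of shallow trees

**Lemma 3.1.** Let $k,r\ge2$ and $n=r^k$. There is a chain $\mathcal T$ of depth $k$ with $|Q|,|\Sigma|\le n^r$ and $D(\mathcal T)\ge (n-2)/r$.

*Proof.* The inputs are the maps $x:[n]\to[n]$ with $x(v)\ge v$ for all $v$ and $x(1)>1$. A query reads $x$ at an $r$-tuple of points, with repetitions allowed. Call $v$ *live* if $x(v)>v$. Call it *terminal* if $v$ is live and $x(v)$ is not.

*Finding a terminal point requires reading $n-2$ values.* Let $h$ denote the least unread point. When a new point $v\neq h$ is read, an adversary answers $x(v)=v$. When $h$ is read, it answers with the next unread point. After at most $n-3$ values have been read, there are unread points $h<h'<h''$. Put $x(h)=h'$, choose $x(h')\in\{h',h''\}$, and map all other unread points to themselves. The unique terminal point is $h$ under the first choice and $h'$ under the second.

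It therefore suffices to build a chain in which every drop determines a terminal point.

*A search procedure.* Split $[n]$ into $r$ equal intervals, split each of these in the same way, and continue down to singletons. Call all these intervals, including $[n]$, *blocks*.

For a set $\gamma\subseteq[n]$ containing $1$, define $s(\gamma,x)$ as follows. Start in the block $[n]$. With one query, read $x$ at the least element of $\gamma$ in each immediate sub-block that meets $\gamma$. Move to the rightmost sub-block in which this element is live, and repeat. Such a sub-block exists because the least element of $\gamma$ in the current block is always live. After $k$ queries we arrive at a live point $s(\gamma,x)\in\gamma$ and know its image.

For $j>\max\gamma$ and $\gamma'=\gamma\cup\{j\}$ we claim:

$(*)$ $s(\gamma',x)$ is either $s(\gamma,x)$ or $j$. It is $j$ whenever $s(\gamma,x)=\max\gamma$ and $j$ is live.

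Let $J$ be the smallest block containing both $\max\gamma$ and $j$. A block that meets $\gamma$ has the same least element for $\gamma$ as for $\gamma'$. The only blocks meeting $\gamma'$ but not $\gamma$ are the proper sub-blocks of $J$ that contain $j$. So the two searches can separate only at $J$. There the search for $\gamma'$ has one extra, rightmost candidate, namely $j$. It takes this candidate exactly when $j$ is live, and then ends at $j$. A search ending at $\max\gamma$ passes through $J$, so $(*)$ follows.

*The chain.* For $\max\gamma\le j\le n$, the tree $T[\gamma,j]$ computes $v=s(\gamma,x)$. If $v<\max\gamma$, it accepts when $x(v)$ exceeds the next element of $\gamma$ after $v$. If $v=\max\gamma$, it accepts when $x(v)>j$.

Define a sequence $\mathcal S(\gamma)$ recursively. It starts with $T[\gamma,\max\gamma]$. Then, for $j=\max\gamma+1,\dots,n$, it continues with $\mathcal S(\gamma\cup\{j\})$ followed by $T[\gamma,j]$.

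Let $\mathcal T=\mathcal S(\{1\})$. Its first tree accepts every input and its last tree rejects every input. The parts of trees that no input reaches can be filled in so that $\mathcal T$ is a chain. With $\gamma'=\gamma\cup\{j\}$, consecutive trees come in two forms.

- *$T[\gamma',n]$ followed by $T[\gamma,j]$.* If $s(\gamma',x)=j$, the first tree rejects. Otherwise, by $(*)$, both trees make the same comparison. So there is no drop here.
- *$T[\gamma,j-1]$ followed by $T[\gamma',j]$.* If $s(\gamma',x)=j$, the second tree accepts, since $j$ is live. Otherwise both trees find the same point $v$. A drop then requires $v=\max\gamma$ and $x(v)=j$. By $(*)$, $j$ is not live, so $\max\gamma$ is terminal. ∎

## 4 Formulas from chains

Fix a chain $\mathcal T$ of depth $k$ and an integer $m\ge2$. Put $\kappa=k^2+k+1$, and call the elements of $[\kappa]$ **colours**. We build a 3-CNF in three stages.

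**The CNF $G$.** There is a variable $w_{p,g,i}$ for each place $p$, each $g\in[k+2]$ and each colour $i$. For a node $\sigma=ua$ and $g\in[k+1]$, write
$$\langle\sigma,g,i\rangle\ =\ w_{\sigma,g,i}\wedge\neg w_{u,g,i}.$$
This conjunction will certify that the input reaches $\sigma$.

The CNF $G$ is the set of the following clauses, for all $g,g'\in[k+1]$ and all colours $i,i'$. Tautologies are omitted.

**(A1)** For each slot $u$:
$$\bigvee_{j\in[\kappa]}\neg w_{u,k+1,j}.$$

**(A2)** For each slot $u=\sigma q$:
$$\langle\sigma,g',i'\rangle\wedge w_{u,g-1,i}\wedge\neg w_{u,g,i}\ \to\ \bigvee_{a\in\Sigma}w_{ua,g,i}.$$
The first conjunct is omitted if $\sigma$ is the root, and the second if $g=1$.

**(A3)** For distinct leaves $\pi,\rho$ of a common tree of $\mathcal T$:
$$\langle\pi,g',i'\rangle\wedge w_{\rho,g,i}\ \to\ w_{\rho,g+1,i}\vee w_{\pi,g+1,i}.$$

**(A4)** For each leaf $\pi$:
$$\langle\pi,g,i'\rangle\ \to\ w_{\pi,g,i}.$$

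**(A5)** For leaves $\pi,\rho_1,\dots,\rho_\kappa$ of a common tree of $\mathcal T$, not necessarily distinct:
$$\langle\pi,g,i'\rangle\ \to\ \bigvee_{j\in[\kappa]}\neg w_{\rho_j,g+1,j}.$$

**(A6)** For each $t<L$, each accepting leaf $\pi$ of $T_t$ and each rejecting leaf $\rho$ of $T_{t+1}$:
$$\neg\langle\pi,g,i\rangle\vee\neg\langle\rho,g',i'\rangle.$$

**The CNF $H$.** Replace every variable $w$ of $G$ by the disjunction of $m$ new variables, its **copies**, and expand into clauses. Thus a positive literal $w$ becomes the disjunction of all its copies. A negative literal $\neg w$ becomes one negated copy, chosen in all possible ways.

**The 3-CNF $\varphi(\mathcal T,m)$.** Every clause $E=\ell_1\vee\dots\vee\ell_d$ of $H$ has $d\ge2$. Introduce new **link variables** $z_{E,1},\dots,z_{E,d-1}$, and replace $E$ by
$$\ell_1\vee z_{E,1},\qquad \neg z_{E,j-1}\vee\ell_j\vee z_{E,j}\quad(1<j<d),\qquad \neg z_{E,d-1}\vee\ell_d.$$

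**Theorem 4.1 (lifting).** Let $B=|Q||\Sigma|$. The 3-CNF $\varphi=\varphi(\mathcal T,m)$ is unsatisfiable, and the following hold with absolute implied constants.

1. $\varphi$ has at most $(B^km)^{O(k^2)}$ clauses.
2. $\mathrm{MSpace}_{\mathbb F}(\varphi)=O(k^3)$ for every field $\mathbb F$.
3. If $\varphi$ has a Resolution refutation of clause space $S<m$, then $D(\mathcal T)\le64k^6S^4$.

Part 1 is a count. There are at most $2kB^k$ places. A clause of $G$ is specified by its family, at most $\kappa+1$ places and at most four indices, however long the chain is. It has at most $\kappa+1$ negative literals and at most $|\Sigma|+\kappa+4$ literals. So it yields at most $m^{\kappa+2}(|\Sigma|+\kappa+4)$ clauses of $\varphi$.

Part 2, which implies unsatisfiability, is proved in Section 5. Part 3 is proved in Section 6, using the following intended assignments to $G$.

**Definition 4.2 (world).** A **marking** is a partial map $R$ from slots to inputs. The slots in its domain are *marked*. A **world** is a triple $(x,R,c)$, where $x$ is an input, $R$ is a marking, and $c$ assigns a colour to every slot. In a world:

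- The **level** of a place $p$ is the number of marked slots above $p$ that $x$ reaches, plus $1$ if $p$ is a node that $x$ reaches.
- A slot $v$ is **active** if $x$ reaches $v$, or if there is a marked slot $u$ above $v$ such that $x$ reaches $u$ and $R(u)$ reaches $v$.
- A colour $i$ **floods** $p$ if some active slot above $p$ has colour $i$.
- The variable $w_{p,g,i}$ is true exactly when $p$ has level at least $g$ or $i$ floods $p$.

For fixed $x$, the variables at $p$ depend only on the marks and colours of the slots above $p$.

**Lemma 4.3.** Every world $(x,R,c)$ satisfies (A1)–(A5). It satisfies a clause (A6) unless $x$ reaches both leaves of that clause.

*Proof.* A node $\sigma=ua$ and the slot $u$ have the same slots above them, so they are flooded by the same colours. Hence $\langle\sigma,g,i\rangle$ implies that $x$ reaches $\sigma$ and that $\sigma$ has level exactly $g$. This proves (A4) and the statement about (A6).

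A slot has level at most $k$ and is flooded by at most $k<\kappa$ colours. This gives (A1).

Under the premise of (A2), $x$ reaches $u$ and $u$ has level $g-1$. So the child $ua$ with $a=q(x)$ has level $g$.

For (A3) and (A5), let $T$ be the common tree and suppose that $x$ reaches $\pi$. Every slot of $T$ reached by $x$ is above $\pi$, so every other leaf of $T$ has strictly smaller level than $\pi$. In (A3), either $i$ floods $\rho$, or $\rho$ has level at least $g$ and so $\pi$ has level at least $g+1$. The conclusion holds in both cases.

Finally, each active slot of $T$ is reached by $x$, or by $R(u)$ for one of the $k$ slots $u$ above $\pi$. Each of these inputs reaches $k$ slots of $T$. So $T$ has at most $k(k+1)<\kappa$ active slots, and some colour $j$ floods no leaf of $T$. Under the premise of (A5), $\rho_j$ has level at most $g$. Therefore $w_{\rho_j,g+1,j}$ is false. ∎

## 5 The monomial space upper bound

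A partial assignment gives twins the complementary values. It **decides** a monomial if it sets some factor to $0$ or all factors to $1$. It decides a polynomial if it decides all its monomials. The next lemma is proved in Appendix A.

**Lemma 5.1 (case analysis).** Let $\mathcal P\cup\{P\}$ be a set of polynomials in the twins of the copies, each with at most two monomials. Suppose that some binary decision tree querying copies has at most $h$ answers $1$ on every branch, and that every branch does one of the following:

- falsifies a clause of $H$;
- decides a member of $\mathcal P$ with value $1$;
- decides $P$ with value $0$.

Then, with $\mathcal P$ in memory and the axioms of $\varphi$ available, PCR can derive $P$ using $2h+O(1)$ additional monomials.

*Proof of Theorem 4.1(2).* For a variable $w$ of $G$, let $\bar w$ be the product of the twins of its $m$ copies. For $g\in[k+1]$ and $i\in[\kappa]$ put
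$$P_{t,g,i}=\Bigg(\prod_{\pi\text{ leaf of }T_t}\bar w_{\pi,g+1,i}\Bigg)\Bigg(1-\prod_{\rho\text{ rejecting leaf of }T_t}\bar w_{\rho,g,i}\Bigg).$$
The equation $P_{t,g,i}=0$ says that if $w_{\rho,g,i}$ holds for a rejecting leaf $\rho$, then $w_{\pi,g+1,i}$ holds for some leaf $\pi$.

The set $\mathcal P_t=\{P_{t,g,i}\}_{g,i}$ has at most $2(k+1)\kappa=O(k^3)$ monomials. All members of $\mathcal P_0$ are zero. We will derive the members of $\mathcal P_{t+1}$ from $\mathcal P_t$ one at a time, and then erase $\mathcal P_t$. At the end we derive $1$ from $\mathcal P_L$. It suffices to give decision trees for Lemma 5.1 with $h=O(k^3)$.

To *evaluate* a variable of $G$, query its copies until one is $1$ or all are $0$. To *scan* a list of variables, evaluate them until one is true or all are false. Earlier answers are reused. Each operation receives at most one answer $1$. If the values found falsify a clause of $G$, then the answers falsify a clause of $H$, and we stop.

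To *descend* a tree $T$, start at its root. At the current node $\sigma$, let $u$ be the next slot of $T$ and proceed as follows.

- Find a colour $i$ with $w_{u,k+1,i}$ false. If there is none, (A1) is falsified.
- Find the least $g$ with $w_{u,g,i}$ false.
- Scan the variables $w_{ua,g,i}$, $a\in\Sigma$. If none is true, (A2) is falsified. Otherwise some $\langle ua,g,i\rangle$ is true, and we move to $ua$.

Unless it stops, the descent ends at a leaf $\pi$ with some $\langle\pi,g,i\rangle$ true. It receives at most $k(\kappa+k+1)$ answers $1$.

The decision tree for $P=P_{t+1,g,i}$ has four steps.

1. Scan $w_{\pi,g+1,i}$ over the leaves $\pi$ of $T_{t+1}$. If one is true, $P$ is decided with value $0$. Otherwise scan $w_{\rho,g,i}$ over the rejecting leaves of $T_{t+1}$. If none is true, $P$ is again decided with value $0$. So assume that $w_{\rho,g,i}$ is true for a rejecting leaf $\rho$.
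2. Descend $T_{t+1}$ to a leaf $\pi'$. If $\pi'$ accepts, then $\pi'\ne\rho$ and (A3) is falsified. So assume that $\pi'$ rejects.
3. Descend $T_t$ to a leaf $\pi$ with $\langle\pi,g_0,i_0\rangle$ true. If $\pi$ accepts in $T_t$, then (A6) is falsified. So assume that $\pi$ rejects.
4. For each colour $j$, evaluate $w_{\pi,g_0,j}$. If it is false, (A4) is falsified. Otherwise scan $w_{\rho',g_0+1,j}$ over the leaves $\rho'$ of $T_t$. If none is true, $P_{t,g_0,j}$ is decided with value $1$. If the scan succeeds for every $j$, then (A5) is falsified.

Every branch has at most $1+2k(\kappa+k+1)+2\kappa=O(k^3)$ answers $1$.

All leaves of $T_L$ reject. So steps 3 and 4 alone, with $t=L$, give a decision tree for deriving $P=1$ from $\mathcal P_L$. ∎

## 6 The clause space lower bound

Fix a Resolution refutation $M_0,\dots,M_\tau$ of $\varphi$ with clause space $S<m$. We use it to find a drop of an unknown input.

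### 6.1 Supporting a configuration

A **piece** is a partial assignment of one of two kinds.

1. It makes one literal over a copy true, and assigns nothing else.
2. For a clause $E=\ell_1\vee\dots\vee\ell_d$ of $H$ and some $j\in[d]$, it makes $\ell_j$ true. It also sets $z_{E,h}=1$ for $h<j$ and $z_{E,h}=0$ for $h\ge j$.

A piece of the second kind satisfies all the clauses of $\varphi$ that replace $E$.

Every piece assigns exactly one copy. If this is a copy of $w_{p,g,i}$, then $p$ is the **place of the piece**. The piece is **legal** in a world if it sets the copy to $0$, or if $w_{p,g,i}$ is true in that world. Two pieces are *compatible* if they agree on their common variables.

**Definition 6.1 (support).** Let $x$ be an input and $R$ a marking. The pair $(x,R)$ **supports** a set $M$ of clauses if there are a colouring $c$ and pairwise compatible pieces $(\beta_C)_{C\in M}$, all legal in $(x,R,c)$, such that $\beta_C$ satisfies $C$.

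**Lemma 6.2 (one step).** If $(x,R)$ supports $M_t$ but not $M_{t+1}$, then this step downloads a clause arising from a clause (A6), and $x$ reaches both leaves of that clause.

*Proof.* Fix a colouring $c$ and pieces for $M_t$. Erasure preserves support. In a resolution step, the pieces of the two premises cannot give opposite values to the resolved variable. So one of them satisfies the resolvent.

Suppose that the step downloads a clause arising from $E\in H$, which in turn arises from $A\in G$. By Lemma 4.3 it is enough to show that support is preserved when $A$ is true in $(x,R,c)$.

If a piece of the second kind for $E$ is already in use, use it again. Otherwise, note that the pieces assign at most $S<m$ copies, and set no copy of a false variable to $1$. Extend these values to all copies, so that the disjunction of the copies of each variable equals its value in the world. The extension makes some literal $\ell_j$ of $E$ true. The piece given by $E$ and $j$ is legal, is compatible with the others, and satisfies the new clause. ∎

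For a clause $C$, let $\Gamma(C)$ be the set of slots that are above the place of some piece satisfying $C$. Put
$$K=k(\kappa+1)S\le4k^3S.$$

**Lemma 6.3 (covering a clause).** Suppose that $(x,R)$ supports $M$, where $|M|<S$. If $x$ reaches at least $K$ slots of $\Gamma(C)$, then $(x,R)$ supports $M\cup\{C\}$.

*Proof.* The *footprint* of a piece of the first kind is the set of slots above its place. For a piece of the second kind, it is the set of slots above any place mentioned in $E$. By inspection of (A1)–(A6), a footprint has at most $k(\kappa+1)$ slots. In (A2), note that all children of $u$ have the same slots above them.

Fix a colouring and pieces for $M$. Their footprints contain fewer than $K$ slots in total. So some $u\in\Gamma(C)$ reached by $x$ lies in none of them. Let $\beta$ be a piece satisfying $C$ whose place $p$ has $u$ above it. Say that $\beta$ assigns a copy of $w_{p,g,i}$.

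An old piece sharing a copy with $\beta$ would have place $p$. One sharing a link variable with $\beta$ would belong to a clause $E$ that mentions $p$. In either case its footprint would contain $u$. Hence $\beta$ shares no variable with the old pieces.

Now recolour $u$ with $i$. Since $u$ is active, $\beta$ becomes legal. The old pieces remain legal, because $u$ is above none of their places. ∎

### 6.2 Changing the input

**Definition 6.4 (position).** A **position** $(X,\Lambda,R)$ consists of a nonempty set $X$ of inputs, a set $\Lambda$ of **locked** slots, and a marking $R$ whose domain is contained in $\Lambda$. We require that:

- every slot above a locked slot is locked;
- every input in $X$ reaches every locked slot;
- the last query of each locked slot is constant on $X$.

A **frontier slot** is an unlocked slot that is reached by every input in $X$, and such that all other slots above it are locked. A **continuation** is a pair $(x,R')$, where $x\in X$ and $R'$ is a marking whose restriction to $\Lambda$ is $R$.

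At most one frontier slot is above any place.

If some $x\in X$ reaches an unlocked slot $v$, then the shortest unlocked slot above $v$ is a frontier slot. Indeed, $x$ reaches that slot, and all answers in it belong to queries that are constant on $X$.

**Lemma 6.5 (changing the input).** Fix a position $(X,\Lambda,R)$, a colouring $c$ and a place $p$.

1. If no frontier slot is above $p$, then the variables at $p$ have the same values in $(x,R',c)$ for all continuations $(x,R')$.
2. Suppose that a frontier slot $u$ is above $p$. Let $y\in X$, and let $(x,R')$ be a continuation with $R'(u)=y$. Then every variable at $p$ that is true in $(y,R,c)$ is true in $(x,R',c)$.

*Proof.* (1) The slots above $p$ that $x$ reaches are exactly the locked ones, and their marks are given by $R$. This determines which slots above $p$ are active. If $p=va$ is a node, then $x$ reaches it exactly when $v$ is locked and $a$ is the common answer on $X$ to the last query of $v$. So the level of $p$ is determined as well.

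(2) The locked slots above $p$ are exactly those strictly above $u$. Suppose that $j$ of them are marked. In $(y,R,c)$ the level of $p$ is at most $j+1$. In $(x,R',c)$ it is at least $j+1$, because $u$ is marked and $x$ reaches it.

It remains to show that a slot $v$ above $p$ which is active in $(y,R,c)$ is also active in $(x,R',c)$. There are three cases.

- $y$ reaches $v$, and $v$ is strictly above $u$. Then $v$ is locked, so $x$ reaches it.
- $y$ reaches $v$, and $u$ is above $v$. Then $v$ is active because $x$ reaches $u$ and $R'(u)=y$.
- $R(u')$ reaches $v$, for some slot $u'$ above $v$ marked by $R$. Then $u'$ is locked, so $x$ reaches $u'$ and $R'(u')=R(u')$. ∎

### 6.3 Finding a drop

Call a clause $C$ **saturated** by $\Lambda$ if $|\Gamma(C)\cap\Lambda|\ge K$. For a configuration $M$, put
$$\Phi_\Lambda(M)=\sum_{C\in M}\min\{K,\ |\Gamma(C)\cap\Lambda|\}.$$
This quantity is at most $KS$, and it does not decrease as $\Lambda$ grows. It increases whenever we lock a new slot of $\Gamma(C)$ for an unsaturated clause $C\in M$.

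*Proof of Theorem 4.1(3).* Let $x_0$ be the unknown input. The algorithm maintains a position $(X,\Lambda,R)$ in which $X$ is the set of inputs consistent with the answers so far.

To *lock* a frontier slot, the algorithm asks the last query of that slot, updates $X$, and adds the slot to $\Lambda$, with or without a mark. The result is a position. The other frontier slots remain frontier slots, and every continuation of the new position is a continuation of the old one.

The algorithm also maintains times $b<e$. After $j$ rounds the following will hold.

- **(I1)** Every continuation supports $M_b$.
- **(I2)** No continuation supports $M_e$.
- **(I3)** $\Phi_\Lambda(M_t)\ge j$ whenever $b<t<e$.

Initially $X=\Omega$, no slot is locked, $b=0$ and $e=\tau$. The invariants hold because $M_0$ is empty and $M_\tau$ contains the empty clause.

While $e>b+1$, the algorithm performs the following round. Here $(X,\Lambda,R)$ always denotes the position at the start of the round.

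*Step 1.* Let $b'$ be the largest time in $[b,e)$ such that $(y,R)$ supports $M_{b'}$ for some $y\in X$. It exists by (I1). Fix such a $y$, together with a colouring and pieces that witness the support. Let $V$ be the set of frontier slots above the places of these pieces, so $|V|\le S$. Lock all slots of $V$ and mark each of them with $y$.

*Step 2.* Let $e'$ be the least time $t\in(b',e)$ such that
$$\Gamma(C)\cap V=\emptyset\quad\text{for every }C\in M_t\text{ not saturated by }\Lambda.\tag{1}$$
If there is no such time, put $e'=e$.

*Step 3.* If $e'<e$, repeat the following for as long as possible. Choose a clause $C\in M_{e'}$ not saturated by the current locked set, and a current frontier slot in $\Gamma(C)$. Lock that slot without a mark. Each repetition increases $\Phi(M_{e'})$, so there are at most $KS$ repetitions.

Let $(X^+,\Lambda^+,R^+)$ be the resulting position. The marking $R^+$ differs from $R$ only on $V$. We check the invariants for this position and the times $b'<e'$.

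*Invariant (I1).* A continuation $(x,R')$ of the new position is a continuation of the old one, and $R'(u)=y$ for all $u\in V$. Apply Lemma 6.5 to the old position, with the colouring from Step 1. It shows that every piece chosen in Step 1 remains legal. So $(x,R')$ supports $M_{b'}$.

*Invariant (I2).* If $e'=e$, the invariant is inherited. Otherwise, suppose that a continuation $(x,R')$ of the new position supports $M_{e'}$, with colouring $c$ and pieces $\beta_C$. Let $U\subseteq M_{e'}$ consist of the clauses not saturated by $\Lambda^+$.

Take $C\in U$, and let $p$ be the place of $\beta_C$. All slots above $p$ belong to $\Gamma(C)$. Since Step 3 has ended, none of them is a frontier slot of the new position. By Lemma 6.5(1), $\beta_C$ is legal in $(x,R^+,c)$.

The clause $C$ is not saturated by $\Lambda$ either. So by (1), no slot above $p$ belongs to $V$. Hence $\beta_C$ is legal in $(x,R,c)$. We conclude that $(x,R)$ supports $U$.

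The other clauses of $M_{e'}$ are saturated by $\Lambda^+$, and $x$ reaches every slot of $\Lambda^+$. Adding them one at a time by Lemma 6.3, we find that $(x,R)$ supports $M_{e'}$. Since $x\in X$ and $b'<e'<e$, this contradicts the choice of $b'$.

*Invariant (I3).* If $b'<t<e'$, then (1) fails at $t$. So Step 1 locked a new slot of $\Gamma(C)$ for some unsaturated $C\in M_t$. Therefore $\Phi_{\Lambda^+}(M_t)\ge\Phi_\Lambda(M_t)+1$.

By (I3), we have $e=b+1$ after at most $KS+1$ rounds. Let $R$ be the final marking. The continuation $(x_0,R)$ supports $M_b$ but not $M_{b+1}$. By Lemma 6.2, this step of the refutation identifies a clause (A6) both of whose leaves $x_0$ reaches. Any index $t$ that gives rise to this clause is a drop of $x_0$, and the algorithm outputs one.

All choices depend only on the refutation and the answers received. The number of queries is at most
$$(KS+1)(S+KS)\le4K^2S^2\le64k^6S^4.\qquad∎$$

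## 7 Separating clause space from monomial space

**Theorem 7.1.** For all integers $k,r\ge2$ there is an unsatisfiable 3-CNF $\varphi_{k,r}$ with at most $2^{O(k^4r\log r)}$ clauses such that, over every field $\mathbb F$,
$$\mathrm{MSpace}_{\mathbb F}(\varphi_{k,r})=O(k^3)\qquad\text{and}\qquad\mathrm{CSpace}(\varphi_{k,r})\ge\frac{r^{(k-1)/4}}{4k^{3/2}}.$$
In particular:

1. For each integer $c\ge1$ and all sufficiently large $N$, some 3-CNF with at most $N$ clauses has monomial space $O(c^3)$ and clause space at least $(\log N)^c$.
2. For all sufficiently large $N$, some 3-CNF with at most $N$ clauses has monomial space $O((\log N)^{3/4})$ and clause space $2^{\Omega((\log N)^{1/4})}$.

*Proof.* Let $\mathcal T$ be the chain of Lemma 3.1, let $n=r^k$, and put $\varphi_{k,r}=\varphi(\mathcal T,n)$. We have $B\le n^{2r}$. By Theorem 4.1, the formula has $n^{O(rk^3)}=2^{O(k^4r\log r)}$ clauses and monomial space $O(k^3)$.

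Its clause space $S$ satisfies either $S\ge n$ or
$$64k^6S^4\ge\frac{n-2}{r}\ge\frac{r^{k-1}}2.$$
Both cases give the stated bound.

For (1), take $k=4c+2$ and $r=\lfloor\varepsilon\log N/\log\log N\rfloor$, with $\varepsilon>0$ small in terms of $c$. For (2), take $r=2$ and $k=\lfloor\varepsilon(\log N)^{1/4}\rfloor$, with $\varepsilon>0$ a small absolute constant. ∎

A 3-CNF with $N$ clauses has at most $3N$ variables. So (2) shows that the equivalence in [PR22] fails without the logarithm of the proof length.

Twin variables are not needed for the constant-space separation. Every monomial in our refutation has degree $O(k^3)$ in the unbarred variables. Substituting $1-\bar z$ for each $z$ gives a Polynomial Calculus refutation in the variables $\bar z$ alone. Its monomial space is $2^{O(k^3)}$, which is constant for fixed $k$.

We have not optimized the exponents. Our clause space lower bounds are $N^{o(1)}$, and we do not determine how large the gap can be when the monomial space is a fixed power of $N$.

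## A Proof of Lemma 5.1

Call a polynomial *cheap* if it can be derived with $\mathcal P$ in memory using $O(1)$ additional monomials, where the constant is absolute. A polynomial with $O(1)$ monomials can be multiplied by any monomial in constant space: multiply by one factor at a time, and erase the previous line.

For a partial assignment $\alpha$, put
$$[\alpha]=\prod_{\alpha(z)=1}z\prod_{\alpha(z)=0}\bar z.$$

*Clauses of $H$ are cheap.* From monomials $\mu z$ and $\nu\bar z$ we obtain $\mu\nu$ in constant space, since
$$\mu\nu=\nu(\mu z)+\mu(\nu\bar z)-\mu\nu(z+\bar z-1).$$
Applying this to the link variables of $E\in H$ in order, and erasing as we go, gives $\mathrm{tr}(E)$.

*If $\alpha$ decides a monomial $\mu$ with value $a$, then $[\alpha](\mu-a)$ is cheap.* First, the polynomials
$$z\bar z=z(z+\bar z-1)-(z^2-z),\qquad \bar z^2-\bar z=\bar z(z+\bar z-1)-z\bar z$$
are cheap. If $a=0$, then $[\alpha]\mu$ is a monomial multiple of some $z\bar z$.

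If $a=1$, write $\mu=\xi_1\cdots\xi_d$ and $\mu_j=\xi_1\cdots\xi_j$. Each $\xi_j$ divides $[\alpha]$, so $[\alpha](\mu_j-\mu_{j-1})$ is a monomial multiple of $\xi_j^2-\xi_j$. Add these differences in order. The running sum $[\alpha](\mu_j-1)$ always has at most two monomials.

*For every complete branch $\alpha$, the polynomial $[\alpha]P$ is cheap.* If $\alpha$ decides $P$ with value $0$, this follows from the preceding claim by linearity. If $\alpha$ falsifies $E\in H$, then $[\alpha]$ is a monomial multiple of $\mathrm{tr}(E)$. If $\alpha$ decides $P'\in\mathcal P$ with value $1$, then
$$[\alpha]=[\alpha]P'-[\alpha](P'-1).$$
In the last two cases $[\alpha]$ is cheap, and hence so is $[\alpha]P$.

*Combining the branches.* Let $c_0$ be a sufficiently large absolute constant. Let $\alpha$ be a vertex of the decision tree such that every path below it has at most $h'$ answers $1$. We show by induction from the leaves that $[\alpha]P$ can be derived with $2h'+c_0$ additional monomials. The leaves were treated above.

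Suppose that $\alpha$ queries $z$. First derive $[\alpha]\bar zP$, using $2h'+c_0$ additional monomials, and keep only this polynomial. Then derive $[\alpha]zP$. Together with the polynomial kept, this uses at most $2+2(h'-1)+c_0$ additional monomials. Finally derive
$$[\alpha]P=[\alpha]zP+[\alpha]\bar zP-[\alpha]P\,(z+\bar z-1)$$
in constant space.

At the root we have $[\alpha]=1$ and $h'=h$, which proves the lemma. ∎
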